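\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\na}{\mathsf a}
\newcommand{\nb}{\mathsf b}
\newcommand{\nc}{\mathsf c}
\newcommand{\nee}{\mathsf e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fK}{\mathfrak K}
\let\wh=\widehat
\let\wt=\widetilde
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Global solutions of the 3-D Prandtl system]{Global solutions of the 3-D Prandtl system near the Rayleigh layer with Gevrey 2 data}
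\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 3-D Prandtl system with a uniform nonzero outer flow has a global smooth solution for every small perturbation of the Rayleigh layer that is Gevrey 2 in the tangential variables and weighted $H^2$ in the normal one. No symmetry, monotonicity or alignment of the velocity is assumed. The solution converges to the Rayleigh layer at almost the rate $t^{-1/2}$. For general 3-D perturbations only finite lower bounds on the lifespan were known, even in the analytic class.
\end{abstract}
\maketitle

\section{Introduction}

The boundary layer created by a uniform stream along a flat wall obeys the Prandtl system
\begin{equation}\label{P}
\left\{\begin{aligned}
&\p_tu+u\cdot\nabla u+w\p_zu-\p_z^2u=0,\quad (t,x,z)\in\R_+\times\R^d\times\R_+,\\
&\dv u+\p_zw=0,\\
&(u,w)|_{z=0}=0,\quad \lim_{z\to+\infty}u=e_1,\\
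&u|_{t=0}=u_0.
\end{aligned}\right.
\end{equation}
Here $u\in\R^d$ is the tangential velocity, $w$ is the normal velocity, and $\nabla$, $\dv$ act in $x$. Our concern is the three-dimensional case $d=2$, but the proof also covers $d=1$. A rotation and a scaling reduce any nonzero constant outer velocity to $e_1$. The basic solution of \eqref{P} is the Rayleigh layer
\[
u^{\rm R}(t,z)=U\Bigl(\frac z{\sqrt{1+t}}\Bigr)e_1,\qquad U(y)=\frac1{\sqrt\pi}\int_0^ye^{-\sigma^2/4}\,d\sigma .
\]
We ask whether small three-dimensional perturbations of $u^{\rm R}$ exist for all time.

The term $w\p_zu$ costs one tangential derivative. In two dimensions monotonicity in $z$ compensates for this loss. It leads to a local theory \cite{OS,AWXY,MW} and, for favorable pressure, to a global one \cite{XZ,JLY}. Without monotonicity the linearized system has solutions growing like $e^{ct\sqrt k}$ at frequency $k$ \cite{GD}, and large solutions can blow up \cite{EE}. In three dimensions, Liu, Wang and Yang \cite{LWY1} found the same instability for shear flows whose direction turns with $z$, even if each component is monotone. Their Sobolev theory \cite{LWY2} accordingly requires a direction independent of $z$. For general data, local well-posedness holds in the analytic class \cite{SC,LCS} and in the Gevrey class 2, the threshold given by these instabilities. The Gevrey result is due to Dietert and G\'erard-Varet \cite{DG} in 2-D and to Li, Masmoudi and Yang \cite{LMY} in 3-D.

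The lifespan of small analytic solutions was first estimated by Zhang and Zhang \cite{ZZ}. Ignatova and Vicol \cite{IV} showed that 2-D analytic perturbations of $u^{\rm R}$ of size $\e$ live at least for a time $\exp(\e^{-1}/\log\e^{-1})$, and left global existence open. Lin and Zhang \cite{LZ} obtained almost global existence for analytic data in 3-D. Paicu and Zhang \cite{PZ} and Wang, Wang and Zhang \cite{WWZ} addressed global existence in 2-D, for analytic and Gevrey 2 data respectively, when the outer flow vanishes or decays in time. Their decay estimates rely on a vanishing vertical mean of $u$. Wall friction does not preserve this property in general, and we use the method of \cite{WWZ} but no statement from these two papers. For 3-D Gevrey 2 data and zero outer flow, Pan and Xu \cite{PX} reached the lifespan $c_M\e^{-M}$ for every $M$, and noted that the available decay is too slow for a global result. To our knowledge, all earlier global results for the unsteady 3-D system assume a symmetry or a special structure of the flow.

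We shall measure regularity along surfaces attached to the flow. Let $\cL=\p_t+u\cdot\nabla+w\p_z-\p_z^2$, and consider a passive scalar $\Theta$ with
\begin{equation}\label{Theta}
\cL\Theta=0,\qquad \Theta|_{z=0}=0,\qquad \Theta|_{t=0}=U(z).
\end{equation}
We write $\Theta=U(y)$ and take $y$ as the normal coordinate. With $s=\log(1+t)$, the unknowns $W$ and $r$ are defined by
\begin{equation}\label{rep}
\begin{split}
&z=Z(t,x,y)=\sqrt{1+t}\int_0^y\frac{dy'}{1+r(s,x-te_1,y')},\\
&u(t,x,Z)=U(y)e_1+\frac1{1+t}W(s,x-te_1,y).
\end{split}
\end{equation}
The Rayleigh layer corresponds to $W=r=0$. For functions of $y>0$ put
\[
\|f\|_{X^k_+}^2=\sum_{j\le k}\|e^{y^2/8}\p_y^jf\|_{L^2}^2,\qquad \|f\|_{X^k_-}=\|\w y^2f\|_{H^k}.
\]
A solution of \eqref{P} on $[0,T]$ will be called a \emph{Gevrey 2 solution} if \eqref{Theta} and \eqref{rep} hold with functions $V_+=W$, $V_-=r$ that are continuous for $s\ge0$ and smooth for $s>0$, such that $\inf(1+r)>0$ and, for some $\delta'>0$,
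\[
e^{\delta'\w{D_x}^{1/2}}V_\pm\in L^\infty(0,S;L^2_xX^2_\pm)\cap L^2(0,S;L^2_xX^3_\pm),\qquad S=\log(1+T).
\]

\begin{thm}\label{main}
Let $d\in\{1,2\}$, $\delta>0$ and $\eta\in(0,\frac14)$. There are $\e_0,C>0$ with the following property. Suppose that $W_0=u_0-U(z)e_1$ vanishes on $z=0$ and that
\begin{equation}\label{small}
\e:=\bigl\|e^{\delta\w{D_x}^{1/2}}W_0\bigr\|_{L^2_xX^2_+}\le\e_0 .
\end{equation}
Then \eqref{P} has a global solution, which is $C^\infty$ up to the wall for $t>0$ and is the unique Gevrey 2 solution on every interval $[0,T]$. For all $t\ge0$,
\begin{gather}
(1+t)^{-\eta}\bigl\|e^{\frac\delta2\w{D_x}^{1/2}}W\bigr\|_{L^2_xX^2_+}
+(1+t)^{-\frac14-\eta}\bigl\|e^{\frac\delta2\w{D_x}^{1/2}}r\bigr\|_{L^2_xX^2_-}\le C\e,\label{gev}\\
\|u(t)-u^{\rm R}(t)\|_{L^\infty}\le C\e(1+t)^{-\frac12+\eta}.\label{dec}
\end{gather}
If $d=2$, the cross flow satisfies $\|u_2(t)\|_{L^\infty}\le C\e(1+t)^{-\frac32+\eta}$.
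\end{thm}

\begin{rmk}
\begin{itemize}
\item[(1)] The direction of $u_0$ may turn with $z$, and neither component has to be monotone. The proof uses both the nonzero stream and the square integrability of the perturbation in $x_1$. Nothing is claimed for periodic perturbations.

\item[(2)] Gevrey regularity is propagated, and uniqueness is proved, along the level surfaces of $\Theta$. At $t=0$ these are the planes $z={\rm const}$. For $t>0$ we prove only $C^\infty$ regularity at fixed $z$. In particular we do not prove that the solution belongs to the uniqueness class of \cite{LMY}.

\item[(3)] The strategy comes from \cite{WWZ}. There the auxiliary unknown of \cite{DG}, which is a linearized normal displacement, splits the loss of one derivative into two halves. Each half is paid by a time-integrable decrease of the Gevrey radius, a device going back to \cite{Ch}, and this rate is controlled by the faster decay of a weaker norm. Here the displacement is made into a coordinate, in the spirit of Crocco's variables and of the diffusive labels of \cite{Co}. The choice \eqref{Theta} removes the shear of $u^{\rm R}$ from the coupling, as the good unknown of \cite{IV} does at the linear level.

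\item[(4)] The decay that is missing in 3-D is supplied by the stream, whose shear spreads the perturbation over a length $t$ in the $x_1$ direction. We capture this with a cross term borrowed from hypocoercivity \cite{Vi,BW}. The pairing of a growing strong norm with a decaying weak one resembles the two-tier method of \cite{GT}.
\end{itemize}
\end{rmk}

We close the introduction with some notation. We write $\w\xi=(1+|\xi|^2)^{1/2}$, and $\wh f$ for the Fourier transform in $x$. Constants, including those in $\lesssim$, depend only on $d,\delta,\eta$ unless otherwise indicated. Throughout,
\begin{gather*}
A_\pm=\p_y^2\pm\tfrac y2\p_y,\qquad m(y)=U(y)-1,\qquad \mu=e^s\xi_1,\\
\beta_+=\tfrac\eta2,\qquad \beta_-=\tfrac14+\tfrac\eta2,\qquad \chi(s)=(1+s)^{1/2}e^{-s/2}.
\end{gather*}
Since $\beta_+<\frac18$ and $\beta_-<\frac38$, we have
\begin{equation}\label{chi}
(1+s)^2\chi(s)e^{\beta_\pm s}\lesssim e^{-s/16}.
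\end{equation}

\section{Preliminaries}

\subsection{Weighted spaces}
Let $(\cdot|\cdot)_+$ and $(\cdot|\cdot)_-$ be the inner products of $L^2(\R_+,e^{y^2/4}dy)$ and $L^2(\R_+,dy)$, with norms $\|\cdot\|_\pm$. Set
\[
Y^k_+=I^k_+=X^k_+,\qquad Y^k_-=H^k,\qquad \|f\|_{I^k_-}=\|\w yf\|_{H^k}.
\]
The norm of $Y^{-1}_\pm$ is defined by duality with $Y^1_\pm$ through $(\cdot|\cdot)_\pm$. For the sign $+$, test functions vanish at $y=0$.

A function of \emph{type $+$} is measured in the $+$ norms and satisfies $f=\p_y^2f=0$ at $y=0$. A function of \emph{type $-$} is measured in the $-$ norms and satisfies $\p_yf=0$ at $y=0$. These conditions are imposed as far as the traces exist. Thus $W$ will be of type $+$ and $r$ of type $-$. We omit the sign when it is clear from the context.

An integration by parts gives
\[
\|f'\|_+^2=\|(e^{y^2/8}f)'\|_{L^2}^2+\int_0^\infty\Bigl(\frac{y^2}{16}+\frac14\Bigr)e^{y^2/4}|f|^2\,dy,
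\]
and therefore
\begin{equation}\label{hardy}
\|yf\|_+\le4\|f'\|_+,\qquad \|e^{y^2/8}f\|_{L^\infty}^2\le2\|f\|_+\|f'\|_+ .
\end{equation}
Let $B=-A_+$ with the Dirichlet condition. Conjugation by $e^{y^2/8}$ and odd reflection turn $B$ into the harmonic oscillator $-\p_y^2+\frac{y^2}{16}+\frac14$ on odd functions. Hence $B$ is self-adjoint for $(\cdot|\cdot)_+$ and $B\ge1$. For $0\le k\le3$ the norm $|f|_k=\|B^{k/2}f\|_+$ is equivalent to $\|f\|_{X^k_+}$ on functions of type $+$, and $|f|_1=\|f'\|_+$.

For a function $f(s,x,y)$ we define the following functions of $(s,\xi)$:
\begin{align*}
\na_f&=\|\wh f\|_{X^2}+|\mu|\|\wh f\|_{Y^0},&\nb_f&=\|\wh f\|_{X^3}+|\mu|\|\wh f\|_{Y^1},\\
\nc_f&=\|\wh f\|_{X^1}+|\mu|\|\wh f\|_{Y^{-1}},&\nee_f&=\w\mu\|\wh f\|_{Y^1}.
\end{align*}
Note that $\nc_f\lesssim\na_f\lesssim\nb_f$ and $\nee_f\lesssim\nb_f$. We shall use the weights
\[
\omega(\xi)=e^{\frac\delta2\w\xi^{1/2}},\qquad \omega_*(\xi)=\w\xi^2e^{\frac{7\delta}{16}\w\xi^{1/2}}\lesssim\w\xi^{-2}\omega(\xi).
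\]
Put $\|f\|_\na=\|\omega\,\na_f\|_{L^2_\xi}$, and likewise for $\nb,\nc,\nee$. These norms depend on $s$.

\begin{lem}\label{wiener}
If $f$ is of type $\pm$, then
\begin{gather}
\|\wh f\|_{I^1}\lesssim\w\mu^{-1/2}\na_f,\qquad \|\wh f\|_{I^2}\lesssim\w\mu^{-1/2}\nb_f,\label{interp}\\
\int\omega_*\|\wh f\|_{I^1}\,d\xi\lesssim\chi\|f\|_\na,\qquad \int\omega_*\|\wh f\|_{I^2}\,d\xi\lesssim\chi\|f\|_\nb.\label{w1}
\end{gather}
If $f$ is of type $+$, then also
\begin{equation}\label{w2}
\int\omega_*\|e^{y^2/8}A_+\wh f\|_{L^\infty}\,d\xi\lesssim e^{-s/4}\|f\|_\nb .
\end{equation}
\end{lem}

\begin{proof}
For $k=1,2$ one has $\|g\|_{I^k}^2\lesssim\|g\|_{Y^{k-1}}\|g\|_{X^{k+1}}$. For the sign $+$ this is the spectral theorem. For the sign $-$, multiply the inequality $\|g\|_{H^k}^2\lesssim\|g\|_{H^{k-1}}\|g\|_{H^{k+1}}$ on $(j,j+1)$ by $\w j^2$ and sum over $j$. This proves \eqref{interp}.

Splitting the integral at $|\xi_1|=1$, we find
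\begin{equation}\label{kernel}
\sup_{\xi_*\in\R^d}\int\w{e^s\xi_1}^{-1}\w{\xi-\xi_*}^{-4}\,d\xi\lesssim\chi(s)^2 .
\end{equation}
So \eqref{w1} follows from the Cauchy--Schwarz inequality. Finally \eqref{hardy} gives
\[
\|e^{y^2/8}A_+\wh f\|_{L^\infty}\lesssim|\wh f|_2^{1/2}|\wh f|_3^{1/2}\le|\wh f|_1^{1/4}|\wh f|_3^{3/4}\lesssim\w\mu^{-1/4}\nb_f .
\]
Since $\int\w\mu^{-1/2}\w\xi^{-4}d\xi\lesssim e^{-s/2}$, we obtain \eqref{w2}.
\end{proof}

\subsection{Product estimates}
If $\xi=\xi'+\xi''$ and $|\xi''|\le|\xi'|$, then
\begin{equation}\label{concave}
\w\xi^{1/2}\le\w{\xi'}^{1/2}+\tfrac12\w{\xi''}^{1/2},
\end{equation}
because $\sqrt{a+b}\le\sqrt a+\frac12\sqrt b$ for $0\le b\le a$.

\begin{lem}\label{prod}
The following estimates hold.
\begin{itemize}
\item[(i)] If $f$ is of type $-$ and $g$ is of type $\pm$, then $\|fA_\pm g\|_\nc\lesssim\chi\|f\|_\na\|g\|_\nb$, where the left side has the sign of $g$.
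\item[(ii)] If $f$ and $g$ are of type $-$, then $\|fg\|_\na\lesssim\chi\|f\|_\na\|g\|_\na$.
\item[(iii)] If at least one of $f,g$ is of type $+$, then $\|fg\|_\nc\lesssim\chi\|f\|_\na\|g\|_\nee$, with either sign on the left.
\end{itemize}
\end{lem}

\begin{proof}
Consider first functions of $y$ alone. In case (i), the embedding $H^1\subset L^\infty$ and \eqref{hardy} give
\begin{equation}\label{y1}
\|fA_\pm g\|_{X^1_\pm}\lesssim\|f\|_{I^1_-}\|g\|_{X^3_\pm},\qquad
\|fA_\pm g\|_{Y^{-1}_\pm}\lesssim\|f\|_{L^2}\|g\|_{I^2_\pm}.
\end{equation}
For a test function $\varphi$, put $\psi=\bar f\varphi$. The boundary conditions give $(A_+g|\psi)_+=-(g'|\psi')_+$ and $(A_-g|\psi)_-=-(g'|\psi'+\frac y2\psi)_-$. Hence
\begin{equation}\label{y2}
\|fA_\pm g\|_{Y^{-1}_\pm}\lesssim\|f\|_{I^1_-}\|g\|_{Y^1_\pm}.
\end{equation}
In case (ii) we have
\[
\|fg\|_{X^2_-}\lesssim\|f\|_{H^1}\|g\|_{X^2_-}+\|g\|_{H^1}\|f\|_{X^2_-},\qquad \|fg\|_{L^2}\lesssim\|f\|_{L^2}\|g\|_{H^1}.
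\]
In case (iii) we have
\[
\|fg\|_{X^1_\pm}\lesssim\|f\|_{Y^1}\|g\|_{Y^1},\qquad \|fg\|_{Y^{-1}_\pm}\lesssim\|fg\|_+\lesssim\|f\|_{Y^0}\|g\|_{Y^1}.
\]

Apply these bounds to $\wh f(\xi')$ and $\wh g(\xi'')$, with $|\mu|\le|\mu'|+|\mu''|$, where $\mu'=e^s\xi_1'$ and $\mu''=e^s\xi''_1$. In case (i), the second bound in \eqref{y1} is used for the term with $|\mu'|$, and \eqref{y2} for the term with $|\mu''|$. By \eqref{interp}, the contribution of the pair $(\xi',\xi'')$ is at most $C(\w{\mu'}^{-1/2}+\w{\mu''}^{-1/2})\,\na_f(\xi')$ times $\nb_g(\xi'')$, $\na_g(\xi'')$ or $\nee_g(\xi'')$, respectively. By \eqref{concave},
\[
\omega(\xi)\lesssim\omega(\xi')\omega(\xi'')\bigl(\w{\xi'}^{-2}+\w{\xi''}^{-2}\bigr).
\]
By \eqref{kernel}, the kernel $(\w{\mu'}^{-1/2}+\w{\mu''}^{-1/2})(\w{\xi'}^{-2}+\w{\xi''}^{-2})$ has $L^2_{\xi'}$ norm at most $C\chi$, uniformly in $\xi$. We conclude by the Cauchy--Schwarz inequality in $\xi'$ and integration in $\xi$.
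\end{proof}

\section{Outline of the proof of Theorem \ref{main}}

\subsection{Reformulation of the system}
Set $\rho=1+r$, $q=\rho^2-1=2r+r^2$, and
\[
\cD=\p_s+e^sm\p_1+W\cdot\nabla,\qquad L_\pm=\p_s+e^sm\p_1-A_\pm\mp1 .
\]

\begin{lem}\label{form}
Let $W,r$ be smooth for $s>0$, with $\rho$ between two positive constants and $W\to0$ as $y\to\infty$. Define $u$ by \eqref{rep}. There is a function $w$ such that \eqref{P} and \eqref{Theta} hold with $\Theta=U(y)$ if and only if
\begin{equation}\label{sys}
\left\{\begin{aligned}
&L_+W=F_+:=-W\cdot\nabla W+qA_+W,\\
&L_-r=F_-:=(1+r)\dv W-W\cdot\nabla r+qA_-r-\tfrac12r(q+r),\\
&W|_{y=0}=0,\quad \p_yr|_{y=0}=0,\quad (W,r)|_{s=0}=(W_0,0).
\end{aligned}\right.
\end{equation}
\end{lem}

\begin{proof}
Write $\wt f$ for a function $f$ expressed in the variables $(s,x-te_1,y)$, and regard $Z$ as a function of these variables. Since $\p_zy=e^{-s/2}\rho$, the chain rule gives
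\[
e^s\cL f=\cD\wt f-\rho^2\p_y^2\wt f+e^s(\cL y)\p_y\wt f .
\]
As $U''=-\frac y2U'$, the equation $\cL U(y)=0$ means that $e^s\cL y=-\frac y2\rho^2$, that is,
\begin{equation}\label{chain}
e^s\cL f=\cD\wt f-\rho^2A_+\wt f\quad\text{for all }f.
\end{equation}
Taking $f=z$, we see that this holds exactly when $e^s\wt w=\cD Z-\rho^2A_+Z$. We make this choice of $w$. Then \eqref{chain} turns $\cL u=0$ into $\cD W-W=\rho^2A_+W$, which is the first equation of \eqref{sys}.

Next, $\p_yZ=e^{s/2}/\rho$ and $\rho^2A_+Z=e^{s/2}(\frac y2\rho-\p_y\rho)$. In the divergence, the terms containing $\nabla Z$ cancel against $[\p_y,\cD]Z$, and
\begin{align*}
e^s\p_yZ\,(\dv u+\p_zw)&=\p_yZ\dv W+\cD\p_yZ-\p_y(\rho^2A_+Z)\\
&=-e^{s/2}\rho^{-2}\bigl(\cD\rho-\rho\dv W-\rho^2A_-\rho+\tfrac12(\rho^3-\rho)\bigr).
\end{align*}
The right side vanishes exactly when the second equation holds. Finally, $\wt w=e^{-s/2}\p_yr$ at $y=0$, and $\Theta|_{t=0}=U(z)$ means $r|_{s=0}=0$.
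\end{proof}

System \eqref{sys} is local. Apart from transport, a tangential derivative appears in the nonlinear coupling only through $\dv W$. The unknown $r$ acts back on $W$ only through the coefficient $A_+W$. The frequency $\xi$ should therefore grow at the rate $(|\xi|\,\|A_+W\|_{L^\infty})^{1/2}$, and \eqref{w2} will make this rate integrable in $s$.

\subsection{The approximate system}
Let $P_n$ be the Fourier projection onto $|\xi|\le n$. With the boundary conditions of \eqref{sys}, we consider
\begin{equation}\label{sysn}
L_\pm V_\pm=P_nF_\pm(V),\qquad V=(V_+,V_-)=(W,r)=P_nV,\qquad V|_{s=0}=(P_nW_0,0).
\end{equation}
On a time interval $J$, for $f$ of type $\pm$, let
\[
\tn f_J=\sup_{s\in J}e^{-\beta_\pm s}\|f\|_\na+\Bigl(\int_Je^{-2\beta_\pm s}\|f\|_\nb^2\,ds\Bigr)^{1/2}.
\]
The weak and the strong quantities to be controlled are
\[
\cN_S=\tn W_{[0,S]}+\tn r_{[0,S]},\qquad
\mathcal T(s)=\sum_\pm\bigl\|e^{\frac{3\delta}4\w{D_x}^{1/2}}V_\pm(s)\bigr\|_{L^2_xY^1_\pm}.
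\]

\subsection{The main estimates}
All constants below are independent of $n$ and of the time interval. The four propositions are proved in Sections \ref{S4}--\ref{S7}, in this order.

\begin{prop}\label{lin}
Let $J=[s_0,S]$ with $s_0\ge0$. For the sign $+$, assume that $g|_{y=0}=0$. For data $f(s_0)$ of type $\pm$, the equation $L_\pm f=g$ has a unique solution of type $\pm$, continuous in the norm $\|\cdot\|_\na$, and
\[
\tn f_J\lesssim e^{-\beta_\pm s_0}\|f(s_0)\|_\na+\Bigl(\int_Je^{-2\beta_\pm s}\|g\|_\nc^2\,ds\Bigr)^{1/2},
\]
whenever the right side is finite.
\end{prop}

\begin{prop}\label{top}
There are $\e_1\in(0,1)$ and $C_0>0$ such that every solution of \eqref{sysn} on $[0,S]$ with $\cN_S\le\e_1$ satisfies
\[
\int_0^Se^{-2C_0s}\,\mathcal T(s)^2\,ds\lesssim\e^2 .
\]
\end{prop}

\begin{prop}\label{low}
Under the same assumption,
\[
\sum_\pm\Bigl(\int_0^Se^{-2\beta_\pm s}\|F_\pm\|_\nc^2\,ds\Bigr)^{1/2}+\cN_S\le C_1(\e+\cN_S^2).
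\]
\end{prop}

\begin{prop}\label{uniq}
Let $V$ be the pair associated with a Gevrey 2 solution, and assume that $\cN_S$ is sufficiently small. Then every Gevrey 2 solution with the same data coincides with it for $0\le s\le S$.
\end{prop}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
\emph{Step 1. Global approximate solutions.} Fix $n$ and $J=[s_0,s_0+\sigma]$ with $\sigma\le1$. Consider the map that sends $V=P_nV$ to the solution of $L_\pm V^{\rm new}_\pm=P_nF_\pm(V)$ with a prescribed value at $s_0$. Since $W$ is of type $+$, $F_+$ vanishes at $y=0$, so Proposition \ref{lin} applies.

On $J$ we have $\|\nabla V_\pm\|_\nee\le C_{n,s_0}\|V_\pm\|_\na$, with $C_{n,s_0}$ bounded for bounded $s_0$. By Lemma \ref{prod} and \eqref{chi}, the map has Lipschitz constant at most $CR+C_{n,s_0}\sigma^{1/2}$ on the ball of radius $R\le1$ for $\tn\cdot_J$. It is therefore a contraction of a ball of radius $O(\e)$, provided that $\e$ is small, $\sigma=\sigma(n,s_0)$ is small, and $e^{-\beta_\pm s_0}\|V_\pm(s_0)\|_\na\lesssim\e$.

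By \eqref{small}, this last condition holds at $s_0=0$. If a solution exists on $[0,s_0]$ with $\cN_{s_0}\le2C_1\e$, it thus extends to $[0,s_0+\sigma]$ with $\cN_{s_0+\sigma}\lesssim\e$. For small $\e_0$ this is less than $\min(\e_1,1/(2C_1))$, and Proposition \ref{low} restores the bound $2C_1\e$. Hence \eqref{sysn} has a global solution $V^n$ with $\cN_\infty\le2C_1\e$.

\smallskip
\emph{Step 2. Passage to the limit.} By Proposition \ref{low} and the equations, $\p_sV^n$ is bounded in $L^2(0,S;H^k_xH^1(0,R))$ for all $k,S,R$. By the Aubin--Lions lemma, a subsequence converges locally uniformly together with its derivatives $\nabla$ and $\p_y$. Along it, $\p_y^2V^n$ converges weakly. Also $(1-P_n)F_\pm(V^n)\to0$ in $L^2((0,S)\times\R^d\times\R_+)$, by the uniform bound on $\|F_\pm\|_\nc$.

The limit $V$ solves \eqref{sys} and satisfies $\cN_\infty\le2C_1\e$, which gives \eqref{gev}. By \eqref{w1},
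\begin{equation}\label{sup}
\|r\|_{L^\infty}\lesssim\e,\qquad \|W\|_{L^\infty}+\|\nabla W\|_{L^\infty}\lesssim\e\chi e^{\beta_+s}\lesssim\e e^{(\eta-\frac12)s}.
\end{equation}
In particular $\frac12\le\rho\le\frac32$.

\smallskip
\emph{Step 3. Smoothness.} Regard $x$ as a parameter. For every $\alpha$, the function $\p_x^\alpha V$ belongs to $L^2_sH^3_y\cap H^1_sH^1_y$ on bounded sets of $(s,y)$, uniformly in $x$. So $\p_x^\alpha V$ and $\p_y\p_x^\alpha V$ are parabolically H\"older continuous with exponent $\frac12$.

Each equation in \eqref{sys} has the form $\p_sf-\rho^2\p_y^2f=N$, where $N$ is a smooth function of $(s,y,V,\p_yV,\nabla V)$. The boundary condition is of homogeneous Dirichlet or Neumann type. For such an equation, the local Schauder estimates \cite[Ch.~IV]{LSU} give two more parabolic derivatives for $f$ than for $\rho$ and $N$, for $s>0$ and up to $y=0$. We apply them to $\p_x^\alpha V$, by induction on $|\alpha|$ and then on the order of regularity. This shows that $V$ is smooth for $s>0$.

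Lemma \ref{form} now yields a global Gevrey 2 solution of \eqref{P}. It is unique by Proposition \ref{uniq}.

\smallskip
\emph{Step 4. Decay.} The equation for $r$ reads
\[
\cD r-\rho^2A_-r+\bigl(1+\tfrac12(q+r)\bigr)r=\rho\dv W,\qquad \p_yr|_{y=0}=0,\quad r|_{s=0}=0.
\]
The coefficient of $r$ is at least $\frac34$. Moreover $r$ is continuous in $s$ with values in $H^2_xH^1_y$, so it tends to zero as $|x|+y\to\infty$, locally uniformly in $s$. The maximum principle and \eqref{sup} give $\|r(s)\|_{L^\infty}\lesssim\e e^{(\eta-\frac12)s}$.

By \eqref{rep}, $z/\sqrt{1+t}=y(1+O(\|r\|_{L^\infty}))$. Since $yU'(y/2)$ is bounded,
\[
\bigl|U(y)-U(z/\sqrt{1+t})\bigr|\lesssim\|r(s)\|_{L^\infty}.
\]
Together with \eqref{rep} and \eqref{sup}, this proves \eqref{dec} and the estimate of $u_2$.
\end{proof}

\section{The linear estimates}\label{S4}

\begin{proof}[Proof of Proposition \ref{lin}]
We fix $\xi$ and write $f,g$ for $\wh f(\xi),\wh g(\xi)$. After odd or even reflection, the semigroups of $A_\pm$ are given by Mehler's formula, and $i\mu mf$ is a lower order term. Existence, uniqueness and continuity in time are therefore classical for each $\xi$, and the identities below are justified by density. The point is to obtain constants independent of $\xi$ and $J$.

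Put $\varphi=\mu f$, so that $\p_s\varphi=\varphi+\mu\p_sf$. Let
\[
N^2=e^{-2\beta_\pm s_0}\na_f(s_0)^2+\int_Je^{-2\beta_\pm s}\nc_g^2\,ds.
\]
Every differential inequality below is multiplied by $e^{-2\beta_\pm s}$ and integrated from $s_0$. It suffices to show that
\begin{equation}\label{mode}
\sup_Je^{-2\beta_\pm s}\na_f^2+\int_Je^{-2\beta_\pm s}\nb_f^2\,ds\lesssim N^2,
\end{equation}
since the proposition then follows by integration against $\omega^2d\xi$.

\subsection*{The sign $+$}
The equation is $\p_sf+i\mu mf+Bf-f=g$. Set
\begin{align*}
P^2&=\sup_Je^{-2\beta_+s}|\varphi|_0^2+\int_Je^{-2\beta_+s}|\varphi|_1^2\,ds,\\
Q^2&=\sup_Je^{-2\beta_+s}|f|_1^2+\int_Je^{-2\beta_+s}|f|_2^2\,ds.
\end{align*}
Pairing the equation with $f$ gives
\[
\tfrac12\tfrac d{ds}|f|_0^2+|f|_1^2-|f|_0^2=\re(g|f)_+ .
\]
Since $B\ge1$, we have $|f|_1^2-(1-\beta_+)|f|_0^2\ge\beta_+|f|_1^2$. Thus $\int_Je^{-2\beta_+s}|f|_1^2\,ds\lesssim N^2$.

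Next pair with $Bf$. As $\re(i\mu mf|Bf)_+=\re(iU'\varphi|f')_+$, we get
\[
\tfrac12\tfrac d{ds}|f|_1^2+|f|_2^2\le|f|_1^2+|\varphi|_0|f|_1+\|g\|_+|f|_2,
\]
and hence
\begin{equation}\label{Q}
Q^2\lesssim N^2+PN .
\end{equation}

The function $\varphi$ satisfies
\[
\tfrac12\tfrac d{ds}|\varphi|_0^2+|\varphi|_1^2=2|\varphi|_0^2+\re(\mu g|\varphi)_+ .
\]
Split the integral $|\varphi|_0^2$ at $y=8$. By \eqref{hardy} and the positivity of $U'$,
\[
2|\varphi|_0^2\le\tfrac12|\varphi|_1^2+C(U'\varphi|\varphi)_+ .
\]
It follows that
\begin{equation}\label{P1}
P^2\lesssim N^2+\int_Je^{-2\beta_+s}(U'\varphi|\varphi)_+\,ds .
\end{equation}

The last term is controlled by the shear. With $G=g-Bf+f$ we have
\[
\p_sf'=-i\mu mf'-iU'\varphi+G',\qquad \p_s\varphi=-i\mu m\varphi+\mu(G+f).
\]
In the derivative of $\re(f'|i\varphi)_+$, the two terms containing $\mu m$ cancel. Using $\varphi(0)=0$ and $\mu f'=\varphi'$, we obtain
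\begin{align*}
\tfrac d{ds}\re(f'|i\varphi)_++(U'\varphi|\varphi)_+
&=-\re\bigl(G\,\big|\,i\varphi'+\tfrac{iy}2\varphi\bigr)_++\re\bigl(\varphi'\,\big|\,i(G+f)\bigr)_+\\
&\le C(\|g\|_++|f|_2)\,|\varphi|_1 .
\end{align*}
The integral in \eqref{P1} is therefore at most $CP(Q+N)$. Combining this with \eqref{Q} gives $P^2\lesssim N^2+Q^2\lesssim N^2+PN$. So $P+Q\lesssim N$.

Finally, $g-im\varphi$ vanishes at $y=0$, and hence
\[
\tfrac12\tfrac d{ds}|f|_2^2+|f|_3^2\le|f|_2^2+|g-im\varphi|_1\,|f|_3 .
\]
Since $|m\varphi|_1\lesssim|\varphi|_1$, this completes the proof of \eqref{mode} for the sign $+$.

\subsection*{The sign $-$}
The equation is $\p_sf+i\mu mf-f''+\frac y2f'+f=g$. Because $\re(\frac y2\varphi'|\varphi)_-=-\frac14\|\varphi\|_-^2$, we have
\[
\tfrac12\tfrac d{ds}\|\varphi\|_-^2+\|\varphi'\|_-^2-\tfrac14\|\varphi\|_-^2=\re(\mu g|\varphi)_- .
\]
As $\beta_->\frac14$, this bounds the terms of \eqref{mode} that contain $\mu$. Since $m$ has Gaussian decay, $\wt g=g-im\varphi$ then satisfies $\int_Je^{-2\beta_-s}\|\wt g\|_{X^1_-}^2\,ds\lesssim N^2$.

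Extend $f$ and $\wt g$ evenly to $\R$. The derivatives $f_j=\p_y^jf$, $j=0,1,2$, solve
\[
\bigl(\p_s-A_-+1+\tfrac j2\bigr)f_j=\p_y^j\wt g.
\]
Let $\varpi=R^2+y^2$, so that $|\varpi'|\le\varpi/R$ and $(y\varpi^2)'\le5\varpi^2$. Pairing with $\varpi^2f_j$ in $L^2(\R)$ gives
\[
\tfrac12\tfrac d{ds}\|\varpi f_j\|^2+\bigl(1-\tfrac1R\bigr)\|\varpi f_j'\|^2-\bigl(\tfrac14+\tfrac1R\bigr)\|\varpi f_j\|^2\le\re(\p_y^j\wt g\,|\,\varpi^2f_j).
\]
Fix $R\ge2$ with $\frac14+\frac1R<\beta_-$. For $j=2$, integrate by parts once on the right. Young's inequality then gives the remaining terms of \eqref{mode}.
\end{proof}

\section{The Gevrey estimates of $W$ and $r$}\label{S5}

\begin{proof}[Proof of Proposition \ref{top}]
Write $\cN=\cN_S\le1$. Lemma \ref{prod}(ii) and \eqref{chi} give $\|q\|_\na\lesssim\|r\|_\na$. The coefficients will be measured by
\begin{gather*}
N_0=\int\omega_*\bigl(\|\wh W\|_{I^1_+}+\|\wh r\|_{I^1_-}+\|\wh q\|_{I^1_-}\bigr)d\xi,\\
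N_+=\int\omega_*\|e^{y^2/8}A_+\wh W\|_{L^\infty}\,d\xi,\qquad N_-=\int\omega_*\|A_-\wh r\|_{L^2}\,d\xi .
\end{gather*}
By Lemma \ref{wiener}, \eqref{chi} and $\frac1{16}+\beta_+<\frac14$,
\begin{equation}\label{coef}
N_0\lesssim\cN e^{-s/16},\qquad \int_0^Se^{s/16}N_+\,ds\lesssim\cN,\qquad \int_0^SN_-^2\,ds\lesssim\cN^2 .
\end{equation}

Let $\vartheta(s)=\vartheta_0e^{-s/16}$ with $\vartheta_0\in(0,1)$, and let $\tau(s)\in[\frac{3\delta}4,\frac{7\delta}8]$ be absolutely continuous. Both will be chosen at the end. We use the multipliers
\[
M_-=e^{\tau(s)\w\xi^{1/2}},\qquad M_+=\vartheta(s)^{-1}\w\xi^{1/2}M_-\ge M_-,
\]
and the energies
\begin{gather*}
\fE=\sum_\pm\|M_\pm V_\pm\|_{L^2_xY^0_\pm}^2,\qquad \fD=\sum_\pm\|M_\pm V_\pm\|_{L^2_xY^1_\pm}^2,\\
\fK=\sum_\pm\|\w{D_x}^{1/4}M_\pm V_\pm\|_{L^2_xY^0_\pm}^2\ge\fE .
\end{gather*}
The operator $e^sm\p_1$ is skew-adjoint and commutes with $M_\pm$. The projection $P_n$ disappears when we pair with $M_\pm^2V_\pm$. Therefore
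\begin{equation}\label{en}
\tfrac12\fE'+\fD-\tau'\fK\le C\fE+\sum_\pm\bigl|(M_\pm F_\pm\,|\,M_\pm V_\pm)_{L^2_xY^0_\pm}\bigr| .
\end{equation}

We split each product according to which factor has the larger frequency. For $\xi=\xi'+\xi''$ with $|\xi''|\le|\xi'|$, \eqref{concave} gives
\begin{equation}\label{M}
M_\pm(\xi)\lesssim M_\pm(\xi')\w{\xi''}^{-2}\omega_*(\xi'').
\end{equation}
We place the low frequency factor in $L^1_\xi$ and use Young's convolution inequality. As a first consequence, since $N_0\lesssim1$,
\begin{equation}\label{q}
\|\w{D_x}^{\gamma}M_-q\|_{L^2_{x,y}}\lesssim\|\w{D_x}^{\gamma}M_-r\|_{L^2_{x,y}},\qquad \gamma\in\{0,\tfrac14\}.
\end{equation}
The constants in the following estimates do not depend on $\vartheta_0$ or $\tau$.

\smallskip\noindent$\bullet$ \underline{The terms $W\cdot\nabla V_\pm$.}
Write $M=M_\pm$. After an integration by parts in $x$, the term $W\cdot\nabla MV_\pm$ contributes at most $CN_0\fE$. In the commutator, let $V_\pm$ carry the frequency $\xi'$ and $W$ the frequency $\xi''$. We claim that
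\begin{equation}\label{comm}
|M(\xi)-M(\xi')|\,|\xi'|\lesssim
\begin{cases}
\w\xi^{1/4}\w{\xi'}^{1/4}M(\xi')\,\omega_*(\xi''),&|\xi''|\le|\xi'|,\\
M(\xi'')\,\omega_*(\xi'),&|\xi''|>|\xi'|.
\end{cases}
\end{equation}
If $|\xi''|\le|\xi'|/2$, use the mean value theorem, the bound $|\nabla_\xi M|\lesssim\w\xi^{-1/2}M$, and \eqref{M} along the segment. In the remaining cases $|\xi'|\le2|\xi''|$, and \eqref{M} suffices. Taking the low frequency factor in $L^\infty_y$, we find that the transport terms contribute at most $CN_0\fK$.

\smallskip\noindent$\bullet$ \underline{The term $(1+r)\dv W$.}
Since $|\xi|M_-\le\vartheta\w\xi^{1/2}M_+$, the term $\dv W$ contributes at most $C\vartheta\fK$. In $r\dv W$, the part in which $W$ has the larger frequency $\xi'$ gives $CN_0\vartheta\fK$. Here we use \eqref{M} and $\w{\xi'}\lesssim\w\xi\w{\xi''}$. The other part gives $CN_0\fE$.

\smallskip\noindent$\bullet$ \underline{The terms $qA_\pm V_\pm$.}
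When $V_\pm$ has the larger frequency, \eqref{y2} and \eqref{M} give the bound $CN_0\fD$. Suppose now that $q$ has the larger frequency $\xi'$. For the sign $+$,
\[
M_+(\xi)\lesssim\vartheta^{-1}\w\xi^{1/4}\w{\xi'}^{1/4}M_-(\xi')\,\omega_*(\xi'').
\]
We take $\wh q$ in $L^2_y$ and $e^{y^2/8}A_+\wh W$ in $L^\infty_y$. By \eqref{q}, the contribution is at most $C\vartheta^{-1}N_+\fK$. For the sign $-$, we take $\wh q$ and $A_-\wh r$ in $L^2_y$, and the test function in $L^\infty_y$. This gives $CN_-\fE^{1/2}\fD^{1/2}$.

\smallskip\noindent$\bullet$ \underline{The term $r(q+r)$.}
By \eqref{M} and \eqref{q}, it contributes at most $CN_0\fE$.

\smallskip
Insert these bounds in \eqref{en}, and take $\e_1$ so small that $CN_0\le\frac14$. We obtain
\begin{equation}\label{en2}
\tfrac12\fE'+\tfrac12\fD-\tau'\fK\le(C_0+CN_-^2)\fE+C_2\bigl(\vartheta+N_0+\vartheta^{-1}N_+\bigr)\fK .
\end{equation}
We now define the radius by
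\[
\tau(s)=\frac{7\delta}8-C_2\int_0^s\bigl(\vartheta+N_0+\vartheta^{-1}N_+\bigr)\,ds' .
\]
The integrand does not involve $\tau$. By \eqref{coef}, the total decrease of $\tau$ is at most $C(\vartheta_0+\cN+\cN/\vartheta_0)$. Choosing first $\vartheta_0$ and then $\e_1$ small makes this at most $\delta/8$. So $\tau$ stays in the required range.

With this choice the terms containing $\fK$ in \eqref{en2} cancel. Gronwall's lemma and \eqref{coef} yield
\[
\int_0^Se^{-2C_0s}\fD\,ds\lesssim\fE(0)\lesssim\e^2 .
\]
Since $\mathcal T^2\lesssim\fD$, the proposition follows.
\end{proof}

\section{The decay estimates}\label{S6}

\begin{proof}[Proof of Proposition \ref{low}]
Let $\mathcal G(s)=e^{-C_0s}\mathcal T(s)$, so that $\|\mathcal G\|_{L^2(0,S)}\lesssim\e$ by Proposition \ref{top}. Because of the gap between the radii $\frac\delta2$ and $\frac{3\delta}4$, a tangential derivative costs only a power of $1+s$:
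\begin{equation}\label{loss}
\|\nabla V_\pm\|_\nee\lesssim(1+s)^2\|V_\pm\|_\nb+\mathcal G(s).
\end{equation}
To see this, put $K=8(C_0+1)/\delta$. For $\w\xi^{1/2}\le K(1+s)$, use $\nee_f\lesssim\nb_f$. For $\w\xi^{1/2}>K(1+s)$, use
\[
|\xi|\w\mu\,\omega(\xi)\lesssim e^se^{-\frac\delta8\w\xi^{1/2}}e^{\frac{3\delta}4\w\xi^{1/2}}\le e^{-C_0s}e^{\frac{3\delta}4\w\xi^{1/2}} .
\]

Write again $\cN=\cN_S\le1$. By Lemma \ref{prod}, \eqref{loss} and $\|q\|_\na\lesssim\|r\|_\na$,
\[
\|F_+\|_\nc\lesssim\chi\|W\|_\na\bigl((1+s)^2\|W\|_\nb+\mathcal G\bigr)+\chi\|r\|_\na\|W\|_\nb .
\]
By \eqref{chi}, $(1+s)^2\chi(\|W\|_\na+\|r\|_\na)\lesssim\cN$. Hence $e^{-\beta_+s}\|F_+\|_\nc$ has $L^2(0,S)$ norm at most $C\cN(\cN+\e)$. Proposition \ref{lin} and \eqref{small} give
\begin{equation}\label{W}
\tn W_{[0,S]}\lesssim\e+\cN^2 .
\end{equation}

For the second equation, the $\nc$ norm of sign $-$ of $\dv W$ is at most $C\|\nabla W\|_\nee$. The same tools give
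\begin{align*}
\|F_-\|_\nc\lesssim{}&(1+\chi\|r\|_\na)\bigl((1+s)^2\|W\|_\nb+\mathcal G\bigr)\\
&+\chi\|W\|_\na\bigl((1+s)^2\|r\|_\nb+\mathcal G\bigr)+\chi\|r\|_\na\|r\|_\nb .
\end{align*}
The factor $(1+s)^2e^{(\beta_+-\beta_-)s}$ is bounded. So $e^{-\beta_-s}\|F_-\|_\nc$ has $L^2(0,S)$ norm at most $C(\tn W_{[0,S]}+\e+\cN^2)$. We conclude with \eqref{W} and Proposition \ref{lin}.
\end{proof}

\section{Uniqueness}\label{S7}

\begin{proof}[Proof of Proposition \ref{uniq}]
Let $\wt V=(\wt W,\wt r)$ correspond to a second Gevrey 2 solution, with radius $\delta'\le\delta/2$. By Lemma \ref{form} it solves \eqref{sys}. The first equation shows that $\p_y^2\wt W=0$ at $y=0$, so $\wt W$ is of type $+$.

Let $(W^\sharp,r^\sharp)=V-\wt V$ and $q^\sharp=(2+r+\wt r)r^\sharp$. Then
\begin{align*}
L_+W^\sharp={}&-W\cdot\nabla W^\sharp-W^\sharp\cdot\nabla\wt W+qA_+W^\sharp+q^\sharp A_+\wt W,\\
L_-r^\sharp={}&(1+r)\dv W^\sharp+r^\sharp\dv\wt W-W\cdot\nabla r^\sharp-W^\sharp\cdot\nabla\wt r\\
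&+qA_-r^\sharp+q^\sharp A_-\wt r-\tfrac12\bigl(3r+3\wt r+r^2+r\wt r+\wt r^{\,2}\bigr)r^\sharp .
\end{align*}
Define $\fE,\fD,\fK$ for $(W^\sharp,r^\sharp)$ as in Section \ref{S5}, now with $\vartheta=1$ and $0\le\tau(s)\le\delta'/4$. Put $\omega_\flat=\w\xi^2e^{\frac{\delta'}4\w\xi^{1/2}}\le\omega_*$. By the subadditivity of $\w\xi^{1/2}$,
\[
M_\pm(\xi)\lesssim M_\pm(\xi')\w{\xi''}^{-3/2}\omega_\flat(\xi'')\quad\text{for all }\xi',\xi'',
\]
with a constant independent of $\delta'$. Likewise, the first line of \eqref{comm} holds for all $\xi',\xi''$, with $\omega_\flat$ in place of $\omega_*$.

In every product we may therefore treat the difference as the high frequency factor. The other factors are measured as in $N_0$ and $N_\pm$, with the weight $\omega_\flat$. For $\wt V$ the resulting quantities are finite: $N_0$ is bounded and $N_\pm\in L^2(0,S)$. This follows from Lemmas \ref{wiener} and \ref{prod}(ii) with a smaller radius.

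Only the terms $qA_+W^\sharp$ and $qA_-r^\sharp$ produce a multiple of $\fD$. Their coefficient involves $V$ alone and is at most $C\cN_S\le\frac14$. The estimates of Section \ref{S5}, together with $\fE\le\fK$, thus give
\[
\tfrac12\fE'-\tau'\fK\le\ell(s)\fK
\]
for some $\ell\in L^1(0,S)$ that does not depend on $\tau$.

Suppose that $V=\wt V$ at a time $s_0<S$, and take $\tau(s)=\frac{\delta'}4-\int_{s_0}^s\ell$. This radius is positive on some interval to the right of $s_0$. On that interval $\fE'\le0$, so $\fE=0$. The set of times at which $V=\wt V$ is closed and contains $0$. Hence it is all of $[0,S]$.
\end{proof}

\end{document}
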